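\documentclass{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{enuma}{\begin{enumerate}[label=\textnormal{(\alph*)}]}{\end{enumerate}}

\newcommand{\RR}{\mathbb R}
\newcommand{\calK}{\mathcal K}
\newcommand{\calH}{\mathcal H}
\newcommand{\calF}{\mathcal F}
\newcommand{\calR}{\mathcal R}
\newcommand{\calE}{\mathcal E}
\newcommand{\bA}{\mathbf A}
\newcommand{\bC}{\mathbf C}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}

\title[Hodge--Riemann relations for non-smooth bodies]{The Hodge--Riemann relations for valuations\\ and non-smooth convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

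\begin{document}

\begin{abstract}
The Hodge--Riemann relations for translation-invariant valuations extend the Alexandrov--Fenchel inequality to higher degrees. They are known to hold for convex bodies with smooth and positively curved boundary and to fail in general. We show that their validity is decided by one body, namely the one that defines primitivity. Provided this body has interior points, the inequalities hold in all degrees and for all choices of the other bodies if and only if its normal cones have dimension at most three. In particular, a $C^1$ boundary suffices. If the boundary is $C^{1,1}$, we also determine the equality cases.
\end{abstract}

\maketitle

\section{Introduction}

Let $\calK(\RR^n)$ be the set of convex bodies, i.e., non-empty compact convex sets, in $\RR^n$. A function $\phi$ on $\calK(\RR^n)$ is a valuation if $\phi(K\cup L)+\phi(K\cap L)=\phi(K)+\phi(L)$ whenever $K\cup L$ is convex. The basic translation-invariant examples are the finite combinations of mixed volumes
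\begin{equation}\label{eq:phi}
\phi(K)=\sum_i z_i\,V(\bA_i,K[n-r]),\qquad z_i\in\RR,\quad \bA_i\in\calK(\RR^n)^r,
\end{equation}
where $K[j]$ stands for $j$ copies of $K$. Denote by $\calK^\infty_+(\RR^n)$ the class of bodies with $C^\infty$ boundary and positive Gauss curvature. By results of Alesker \cite{Alesker} and of Knoerr \cite{Knoerr} and van Handel (see \cite[\S2.2]{BKW}), the real smooth valuations of degree $n-r$ are precisely those of the form \eqref{eq:phi} with all bodies in $\calK^\infty_+(\RR^n)$. Up to positive constants, the Bernig--Fu convolution \cite{BernigFu} of such valuations concatenates the tuples $\bA_i$.

Fix $1\le r\le \frac n2$ and reference bodies $C_0$ and $\bC=(C_1,\dots,C_{n-2r})$. The valuation \eqref{eq:phi} is called \emph{primitive} if
\begin{equation}\label{eq:prim}
\sum_i z_i\,V(\bA_i,C_0,\bC,K[r-1])=0\qquad\text{for all }K\in\calK(\RR^n).
\end{equation}
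The Hodge--Riemann relations concern the sign, for primitive $\phi$, of
\[
Q(\phi)=(-1)^r\sum_{i,j}z_iz_j\,V(\bA_i,\bA_j,\bC).
\]
For $r=1$ the inequality $Q(\phi)\geq0$ is the Alexandrov--Fenchel inequality. For general $r$ it was proved by McMullen \cite{McMullen} for strongly isomorphic simple polytopes, and it was conjectured by Kotrbat\'y \cite{Kotrbaty} for smooth valuations. Kotrbat\'y and Wannerer \cite{KW} confirmed the conjecture for Euclidean balls as reference bodies by constructing highest weight vectors. The conjecture was then settled in full.

\begin{theorem}[Bernig--Kotrbat\'y--Wannerer \cite{BKW}]\label{thm:BKW}
Let $C_0,\dots,C_{n-2r}$ and the bodies in the tuples $\bA_i$ belong to $\calK^\infty_+(\RR^n)$. If $\phi$ is primitive, then $Q(\phi)\ge0$, with equality only if $\phi=0$.
\end{theorem}

The same paper proves the hard Lefschetz theorem for smooth valuations. It also extends Theorem~\ref{thm:BKW} to tuples $\bA_i$ of bodies with $C^{1,1}$ support functions, the reference bodies remaining in $\calK^\infty_+(\RR^n)$. To our knowledge this is the most general result available.

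For $r=1$, the inequality extends to all convex bodies by approximation. For $r\geq2$ this argument breaks down, since \eqref{eq:prim} comprises infinitely many equations and is destroyed by perturbations. In fact, van Handel \cite[\S6]{vanHandel} showed that the inequality can fail for $r=2$. This raises the question which convex bodies satisfy the Hodge--Riemann relations.

\subsection{Main results}
We show that a condition is needed on $C_0$ only, and we identify it. Recall that the normal cone of $K$ at $y\in K$ is $\{x\mid\langle x,y\rangle=h_K(x)\}$, where $h_K$ is the support function.

\begin{theorem}\label{thm:A}
For $C_0\in\calK(\RR^n)$ with non-empty interior, the following are equivalent.
\begin{enuma}
\item Every normal cone of $C_0$ has dimension at most three.
\item For every $1\le r\le\frac n2$, arbitrary convex bodies $C_1,\dots,C_{n-2r}$, and arbitrary tuples $\bA_i$ of convex bodies, \eqref{eq:prim} implies $Q(\phi)\ge0$.
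\item The assertion of \textnormal{(b)} holds for $r=2$ and all smooth $\phi$.
\end{enuma}
\end{theorem}

Item (c) is void if $n\le3$. Note that in (b) all bodies other than $C_0$ may be polytopes or have empty interior. This is new already when $C_0$ is a ball.

We say that a ball rolls freely in $K$ if some Euclidean ball of positive radius is a Minkowski summand of $K$. Equivalently, $K$ has interior points and a $C^{1,1}$ boundary.

\begin{theorem}\label{thm:B}
Let $\phi$ be given by \eqref{eq:phi} with arbitrary convex bodies, and consider the condition
\begin{equation}\label{eq:kernel}
\sum_i z_i\,V(\bA_i,\bC,K[r])=0\qquad\text{for all }K\in\calK(\RR^n).
\end{equation}
\begin{enuma}
\item If a ball rolls freely in $C_0$, the tuple $\bC$ is arbitrary, and $\phi$ is primitive, then $Q(\phi)=0$ if and only if \eqref{eq:kernel} holds.
\item If a ball rolls freely in each of $C_1,\dots,C_{n-2r}$, then \eqref{eq:kernel} holds if and only if $\phi=0$.
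\end{enuma}
\end{theorem}

Item (b) is the injectivity part of the hard Lefschetz theorem. Together, the two theorems give the following.

\begin{corollary}
Theorem~\ref{thm:BKW} holds for all reference bodies with interior points and $C^{1,1}$ boundary, without any assumption on the tuples $\bA_i$.
\end{corollary}

Condition (a) of Theorem~\ref{thm:A} does not suffice for the equality statement, see Remark~\ref{rem:equality}. We have not been able to decide whether Theorem~\ref{thm:B} remains true for bodies whose boundary is merely $C^1$. For $r=1$ much more is known about equality, see \cite[Theorem 7.6.8]{Schneider} and the recent preprint \cite{XiongZou}.

\subsection{Further discussion}
Our proof does not use Theorem~\ref{thm:BKW}, and the given bodies are not replaced by smooth ones. Instead, we attach to them a complete K\"ahler metric on the product of a Euclidean space and a torus, and we show that every relation between mixed volumes holds in its $L^2$ cohomology (\S\ref{s:Hodge}). A Cayley construction moves $\phi$ to the middle degree. We then let the polarization degenerate in the direction of $C_0$. The Hodge norms stay bounded (\S\ref{s:norm}), and the hypothesis on the normal cones forces the non-primitive part of $\phi$ to tend to zero (\S\ref{s:HR}).

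Several ingredients have well-known origins. K\"ahler metrics of this kind were brought into convexity by Gromov \cite{Gromov:Convex}, and X.~Wang \cite{Wang} used $L^2$ methods on them to prove the Alexandrov--Fenchel inequality. The estimates of \S\ref{s:Laplace} are familiar from the entropic barrier \cite{BubeckEldan}. Theorem~\ref{thm:gap} combines the argument of Donnelly--Fefferman and Gromov \cite{DF,Gromov:Hyperbolic} with the second $\mathfrak{sl}_2$-action of semi-flat mirror symmetry \cite{Leung}; see \cite{Akagawa} for related vanishing theorems. Theorem~\ref{thm:norm} is a Hilbert space version of some of Schmid's norm estimates \cite{Schmid}. The Cayley body takes the place of the descent lemma in \cite{Cattani}, and the proof of Proposition~\ref{pro:tight} borrows Nash's decomposition into primitive metrics \cite{Nash}. Finally, Theorem~\ref{thm:A} is analogous to the theorem of de Cataldo and Migliorini on semismall maps \cite{dCM}. See \cite{Hu,LiZheng} for recent work on nef classes in that finite-dimensional setting.

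\section{Convex bodies and mixed volumes}

Our reference for convex geometry is \cite{Schneider}. We write $B$ for the unit ball of $\RR^n$. Every body in $\calK^\infty_+(\RR^n)$ is a summand of a ball. If $K_1,\dots,K_j$ lie in a $j$-dimensional subspace $E$, then
\begin{equation}\label{eq:proj}
\tbinom nj V(K_1,\dots,K_n)=V_E(K_1,\dots,K_j)\,V_{E^\perp}(K_{j+1}|E^\perp,\dots,K_n|E^\perp),
\end{equation}
where the bar denotes orthogonal projection.

\subsection{Polynomials in convex bodies}
Consider real polynomials in variables $\mu_K$, $K\in\calK(\RR^n)$. Put $V(\mu_{K_1}\cdots\mu_{K_n})=V(K_1,\dots,K_n)$ and extend linearly. For $\psi$ homogeneous of degree $j$, we write $\psi\equiv0$ if $j>n$ or if $V(\psi\psi')=0$ for all homogeneous $\psi'$ of degree $n-j$. By polarization, the latter means that the valuation $K\mapsto V(\psi\mu_K^{n-j})$ vanishes. From now on $\phi$ denotes the polynomial of degree $r$ underlying \eqref{eq:phi}, and
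\[
m=n-2r,\qquad\Omega=\mu_{C_1}\cdots\mu_{C_m}.
\]
Thus \eqref{eq:prim} reads $\phi\mu_{C_0}\Omega\equiv0$, \eqref{eq:kernel} reads $\phi\Omega\equiv0$, and $Q(\phi)=(-1)^rV(\phi^2\Omega)$.

\subsection{Currents}
Let $(x,\theta)$ be the coordinates on the complex manifold $\RR^n\times(\RR/\mathbb Z)^n$, with holomorphic coordinates $x+\sqrt{-1}\,\theta$. For a function $v$ on $\RR^n$ put
\[
\omega_v=\sum_{i,j}\partial_i\partial_jv\,dx_i\wedge d\theta_j=d\Big(\sum_j\partial_jv\,d\theta_j\Big).
\]
This is a positive multiple of $dd^cv$. For finite convex functions $v_i$, the Bedford--Taylor product $\omega_{v_1}\cdots\omega_{v_j}$ is a closed positive current. It is local, symmetric, and multilinear in the $v_i$, and weakly continuous under locally uniform convergence. By the Chern--Levine--Nirenberg inequality, its mass over a ball is bounded in terms of the suprema of the $|v_i|$ on a larger ball. See \cite[Chapter III]{Demailly} for these facts.

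For a homogeneous polynomial $\psi$, let $T_\psi$ be the current obtained by substituting $\omega_{h_K}$ for $\mu_K$.

\begin{lemma}\label{lem:current}
If $\psi\equiv0$, then $T_\psi=0$.
\end{lemma}

\begin{proof}
Let $j$ be the degree of $\psi$. The cases $j=0$ and $j>n$ are trivial. For $j=n$, polarize the fact that the Monge--Amp\`ere measure of $h_K$ is $\vol(K)\delta_0$.

Let $0<j<n$, and let $U^j$ be the span of the constant forms $\omega_{\ell_1^2}\cdots\omega_{\ell_j^2}$ with linear functions $\ell_i$. The current $T_\psi$ takes values in $U^j$. Each generator is a multiple of one with orthonormal $\ell_i$, so the Euclidean Hodge star maps $U^j$ to $U^{n-j}$. It therefore suffices to show that $T_\psi\,\omega_{\ell_1^2}\cdots\omega_{\ell_{n-j}^2}=0$ for orthonormal $\ell_i$.

Put $E=\bigcap\ker\ell_i$. Up to a constant, $\omega_{v_1}\cdots\omega_{v_j}\omega_{\ell_1^2}\cdots\omega_{\ell_{n-j}^2}$ is the integral over $a\in E^\perp$ of the mixed Monge--Amp\`ere measures of the restrictions of the $v_i$ to $E+a$. This is clear for smooth $v_i$ and follows in general by continuity. Let $a\ne0$ and $F=E\oplus\RR a$. Under radial projection to the unit sphere of $F$, the Monge--Amp\`ere measure of $h_K|_{E+a}$ becomes $\langle u,a/|a|\rangle\,dS(K|F,u)$ on a hemisphere, where $S$ is the surface area measure in $F$. By polarization, it remains to see that the signed measure obtained from $\psi$ by taking mixed area measures of projections to $F$ is zero. By \eqref{eq:proj}, its integral against $h_K$, $K\subset F$, is a multiple of $V(\psi\mu_K\mu_{I_1}\cdots\mu_{I_{n-j-1}})=0$, where the $I_i$ are segments spanning $F^\perp$.
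\end{proof}

\subsection{The Cayley body}
We identify $\RR^n$ with $\RR^n\times\{0\}\subset\RR^n\times\RR^m$. The current $T_\psi$ of a polynomial in bodies of $\RR^n$, formed in $\RR^{n+m}$, is the pullback of the one formed in $\RR^n$. Put
\begin{equation}\label{eq:Cayley}
H=\conv\Big(\{0\}\cup\bigcup_{i=1}^m\big(C_i\times\{e_i\}\big)\Big),\qquad Z=\prod_{i=1}^m(\mu_H-\mu_{C_i}).
\end{equation}
If $m=0$, then $H=\{0\}$ and $Z=1$.

\begin{lemma}\label{lem:Cayley}
One has $T_{\mu_HZ}=0$.
\end{lemma}

\begin{proof}
Let $f_0=0$ and $f_i(x,t)=h_{C_i}(x)+t_i$. Then $h_H=\max_if_i$, and our current is $\prod_{i=0}^m(\omega_{h_H}-\omega_{f_i})$. In the $i$-th factor, replace $h_H$ by $\max(h_H,f_i+\varepsilon)$. The factor then vanishes on the open set $\{f_i+\varepsilon>h_H\}$. These sets cover $\RR^{n+m}$, so the product is zero. Now let $\varepsilon\to0$.
\end{proof}

\section{The logarithmic Laplace transform}\label{s:Laplace}

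In this section $K\in\calK(\RR^N)$ is arbitrary, and the constants implied by $\lesssim$ and $\asymp$ do not depend on $K$, $x$, $\xi$, or $\tau$. We write $g[\xi]$ for the value of a quadratic form $g$ at $\xi$. Put
\[
u_K(x)=\log\int_Ke^{\langle x,y\rangle}dy,\qquad g_K=\nabla^2u_K,
\]
where $dy$ is the Lebesgue measure on the affine hull of $K$. The form $g_K(x)$ is governed by the cap
\[
K_x=\{y\in K\mid\langle x,y\rangle\ge h_K(x)-1\}
\]
and its width $w_K(x,\xi)=\max\{\langle\xi,y-y'\rangle\mid y,y'\in K_x\}$.

\begin{lemma}\label{lem:caps}
Let $y_0\in K$ satisfy $\langle x,y_0\rangle=h_K(x)$, and write $w=w_K(x,\xi)$.
\begin{enuma}
\item $g_K(x)[\xi]\asymp w^2$, and $|\partial_\xi^ju_K(x)|\lesssim w^j$ for each fixed $j\ge2$.
\item $|\langle\nabla u_K(x)-y_0,\xi\rangle|\lesssim w$.
\item If $w\le1$, then $0\le h_K(x+\xi)-\langle y_0,x+\xi\rangle\le1$.
\end{enuma}
\end{lemma}

\begin{proof}
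We may assume $y_0=0$. For $s\geq1$, convexity gives $K\cap\{\langle x,\cdot\rangle\ge-s\}\subset sK_x$. Hence $|\langle\xi,y\rangle|\le\max(1,-\langle x,y\rangle)\,w$ on $K$, which proves (c). It also follows that the measure $e^{\langle x,y\rangle}dy$ on $K$ has mass $\asymp\vol(K_x)$ and that, after normalizing it, the $j$-th absolute moment of $\langle\xi,y\rangle$ is $\lesssim w^j$. As the derivatives of $u_K$ are the cumulants, this yields (b) and the upper bounds in (a). Finally, the normalized measure dominates a constant multiple of the uniform probability measure on $K_x$. For the latter, the variance of $\langle\xi,y\rangle$ is $\gtrsim w^2$ by John's theorem.
\end{proof}

\begin{corollary}\label{cor:caps}
\begin{enuma}
\item $g_K(x)[x]\lesssim1$.
\item For $\tau\ge1$ one has $g_K\lesssim g_{\tau K}\lesssim\tau^2g_K$ and $|\partial_\xi(\tau^{-1}u_{\tau K}-u_K)|^2\lesssim g_K[\xi]$. As $\tau\to\infty$, $\tau^{-1}u_{\tau K}\to h_K$ locally uniformly.
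\item If $K$ is a summand of $K'$, then $g_K\lesssim g_{K'}$.
\item $w_K(0,\xi)\ge w_K(x,\xi)\ge w_K(0,\xi)/(1+|x|\diam K)$.
\item For $x,\xi\in\RR^n$ with $|x|\ge1$, one has $g_B(x)[\xi]\gtrsim|\xi|^2/|x|^2+|\xi^\perp|^2/|x|$, where $\xi^\perp$ is the component of $\xi$ orthogonal to $x$.
\end{enuma}
\end{corollary}

\begin{proof}
Item (a) holds since $w_K(x,x)\le1$. For (b), note that $(\tau K)_x=\tau K_{\tau x}$, that $K_{\tau x}$ lies in $K_x$ and contains a translate of $\tau^{-1}K_x$, and that the gradient of $\tau^{-1}u_{\tau K}$ at $x$ is $\nabla u_K(\tau x)$. The convergence is Laplace's principle. In (c), a translate of $K_x$ lies in $K'_x$. In (d), $K_x$ contains a translate of $K/(1+|x|\diam K)$. For (e), use (d) and the fact that $B_x$ contains a disc of radius $|x|^{-1/2}$ orthogonal to $x$.
\end{proof}

\section{Hodge theory}\label{s:Hodge}

Fix a finite family $\calF$ of convex bodies in $\RR^N$, $N\geq2$, whose sum has interior points, and put $g_\calF=\sum_{K\in\calF}g_K$. We call a smooth function $v$ on $\RR^N$ \emph{admissible} if $|\nabla^2v[\xi]|\le c\,g_\calF[\xi]$ for some $c$. We call it \emph{polarizing} if, in addition, $\nabla^2v\ge c'g_\calF$ for some $c'>0$.

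For polarizing $v$, the form $\omega_v$ is a K\"ahler form on $X=\RR^N\times(\RR/\mathbb Z)^N$, with metric $\nabla^2v[dx]+\nabla^2v[d\theta]$. This metric is complete by Corollary~\ref{cor:caps}(d). Its volume is finite because the gradient of $\sum_{K\in\calF}u_K$ is injective and bounded. By Corollary~\ref{cor:caps}(a),
\[
\nu(v)=\sup_x\nabla^2v(x)[x]<\infty.
\]

All differential forms below are invariant under the torus, and harmonic forms are understood to be square-integrable. We use the standard $L^2$ theory of complete K\"ahler manifolds, see \cite[\S1]{Gromov:Hyperbolic}. Thus $d+d^*$ and the Laplacian $\Delta$ are essentially self-adjoint, and harmonic forms are closed and coclosed. Moreover, $\Delta$ commutes with $\omega_v\wedge$, with its adjoint, and with the decomposition into complex types.

\subsection{The spectral gap}

\begin{theorem}\label{thm:gap}
Let $v$ be polarizing with $\nu(v)\le\nu$, and let $P$ be the orthogonal projection onto the harmonic forms.
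\begin{enuma}
\item Every harmonic form is a sum of forms of complex type $(p,p)$.
\item For every bounded smooth $\chi\colon\RR^N\to\mathbb C$ one has $\|P\chi-\chi P\|\le c\sup|d\chi|$, where $c$ depends only on $N$ and $\nu$.
\end{enuma}
\end{theorem}

\begin{proof}
Say that a form has bidegree $(p,q)$ if it has degree $p$ in $dx$ and degree $q$ in $d\theta$. This decomposition is orthogonal and $d$ has bidegree $(1,0)$, so $\Delta$ preserves it. Put $\calR=\sum_jdx_j\wedge\iota_{\partial/\partial\theta_j}$. The adjoint of $\calR$ is $\calR^*=\sum_jd\theta_j\wedge\iota_{\partial/\partial x_j}$, and $[\calR^*,\calR]=q-p$ in bidegree $(p,q)$. The operator $\calR-\calR^*$ generates the circle action that defines the complex types, so it commutes with $\Delta$. Separating bidegrees, we see that $\calR$ and $\calR^*$ both commute with $\Delta$.

Consider the vector field $Y=\sum_jx_j\,\partial/\partial\theta_j$. It satisfies $|Y|^2\le\nu$, and by Cartan's formula $\calR=d\iota_Y+\iota_Yd$ on invariant forms. If $\alpha$ has compact support and bidegree $(p,q)$ with $q>p$, then
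\[
\|\alpha\|^2\le\|\calR\alpha\|^2\le\sqrt\nu\,\big(\|\alpha\|\,\|d^*\calR\alpha\|+\|d\alpha\|\,\|\calR\alpha\|\big)\le2\sqrt\nu\,\|\calR\|\,\|\alpha\|\,(\Delta\alpha,\alpha)^{1/2}.
\]
In the last step we used that $\calR^*\calR$ commutes with $\Delta$. Since $\|\calR\|$ depends only on $N$, we get $\Delta\ge c_0=c_0(N,\nu)>0$ in these bidegrees. The complex structure interchanges $(p,q)$ and $(q,p)$, so the same holds whenever $p\ne q$. Consequently, harmonic forms have bidegrees $(p,p)$ only. They are therefore annihilated by $\calR$ and $\calR^*$, which proves (a).

The operator $d+d^*$ maps bidegree $(p,p)$ to bidegrees $(p\pm1,p)$. Hence the spectrum of $\Delta$ avoids $(0,c_0)$ in all bidegrees. For harmonic $\alpha$ one has $\|(d+d^*)(\chi\alpha)\|\le2\sup|d\chi|\,\|\alpha\|$, and thus $\|(1-P)\chi P\|\le2c_0^{-1/2}\sup|d\chi|$. Taking adjoints gives the same bound for $P\chi(1-P)$, and (b) follows.
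\end{proof}

\subsection{Lefschetz operators}
Let $\calH$ be the space of real closed $L^2$ forms modulo the closure of the differentials of compactly supported forms. It is the same for all polarizing $v$, and each class has a unique $v$-harmonic representative. This representative minimizes the $L^2$ norm in its class, and its norm is the \emph{Hodge norm} $\|\cdot\|_v$. By Theorem~\ref{thm:gap}, $\calH=\bigoplus_{p=0}^N\calH^p$, where $\calH^p$ consists of the classes of degree $2p$. The space $\calH^0$ is spanned by $1$. The pairing $\langle\alpha,\beta\rangle=\int_X\alpha\wedge\beta$ is symmetric and non-degenerate, and $|\langle\alpha,\beta\rangle|\le\|\alpha\|_v\|\beta\|_v$.

For admissible $f$, multiplication by $\omega_f$ induces a bounded operator $L_f$ on $\calH$. These operators commute and are symmetric with respect to the pairing. If $|df|$ is bounded, then $\omega_f$ is the differential of a bounded form, so $L_f=0$. If $u_K$ is admissible, we abbreviate $L_K=L_{u_K}$. By Corollary~\ref{cor:caps}(b), $L_{\tau K}=\tau L_K$ for $\tau\ge1$. For a polynomial $\psi$ in such bodies, $\psi(L)$ denotes the operator obtained by substituting $L_K$ for $\mu_K$. For $t_i>0$, the gradient of $\sum t_iu_{K_i}$ maps $\RR^N$ onto the relative interior of $\sum t_iK_i$, and injectively if this sum has interior points. Hence, as in \cite{Gromov:Convex},
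\begin{equation}\label{eq:degree}
\langle\psi(L)1,1\rangle=N!\,V(\psi)\qquad\text{if $\psi$ has degree }N.
\end{equation}

Let $v$ be polarizing. Since the Lefschetz decomposition of forms preserves harmonicity, $\calH$ has an orthogonal Lefschetz decomposition with respect to $L_v$. If $\alpha\in\calH^p$ and $L_v^{N-2p+1}\alpha=0$, then Weil's formula for the Hodge star and Theorem~\ref{thm:gap}(a) give
\begin{equation}\label{eq:Weil}
\|L_v^j\alpha\|_v^2=(-1)^p\frac{j!}{(N-2p-j)!}\langle L_v^{N-2p}\alpha,\alpha\rangle,\qquad0\le j\le N-2p.
\end{equation}
In particular, \emph{the Hodge norm depends only on the operator $L_v$}. We record four properties, with constants depending only on $N$.

\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $\|\alpha\|_{tv}^2=t^{N-2p}\|\alpha\|_v^2$ for $\alpha\in\calH^p$ and $t>0$.
\item\label{H2} $\|L_f\alpha\|_v\lesssim\|\alpha\|_v$ if $-\nabla^2v\le\nabla^2f\le\nabla^2v$.
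\item\label{H3} $(-1)^p\langle L_v^{N-2p}\alpha,\alpha\rangle\ge\|\alpha\|_v^2-c\,\|L_v^{N-2p+1}\alpha\|_v^2$ for $\alpha\in\calH^p$ and $2p\le N$.
\item\label{H4} For $\alpha\in\calH^1$, $\|\alpha\|_v^2$ is a fixed linear combination of $\langle L_v^{N-2}\alpha,\alpha\rangle$ and $\langle L_v^{N-1}\alpha,1\rangle^2/\langle L_v^N1,1\rangle$.
\end{enumerate}
The first two are pointwise computations. The last two follow from \eqref{eq:Weil}; for \ref{H3}, note that the component of $\alpha$ in $L_v\calH^{p-1}$ has norm $\lesssim\|L_v^{N-2p+1}\alpha\|_v$.

\subsection{Relations between mixed volumes}

\begin{theorem}\label{thm:relations}
Let $\psi$ be a homogeneous polynomial in the bodies of $\calF$. If $T_\psi=0$, then $\psi(L)1=0$.
\end{theorem}

\begin{proof}
We use the metric $g=g_\calF$ and integrate with respect to its volume measure. Let $\Psi_\tau$ be the form obtained from $\psi$ by substituting $\omega_{\tau^{-1}u_{\tau K}}$ for $\mu_K$. By Corollary~\ref{cor:caps}(b), $\Psi_\tau$ represents $\psi(L)1$ for every $\tau\ge1$, and $\Psi_\tau\to T_\psi=0$ weakly as $\tau\to\infty$. Let $\eta$ be a harmonic form of complementary degree. We claim that
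\begin{equation}\label{eq:tail}
\lim_{R\to\infty}\ \sup_{\tau\ge1}\int_{|x|\ge R}|\Psi_\tau|\,|\eta|=0.
\end{equation}
This implies $\langle\psi(L)1,\eta\rangle=\lim_{\tau\to\infty}\int\Psi_\tau\wedge\eta=0$, and hence the theorem.

Put $\calE(x,\rho)=\{x+\xi\mid g(x)[\xi]<\rho^2\}$. By Lemma~\ref{lem:caps}(a), for $j\geq2$ the $j$-th derivative of the potential of $g$ is bounded with respect to $g$. The case $j=3$ yields $\rho>0$, independent of $x$, such that $\frac12g(x)\le g\le2g(x)$ on $\calE(x,4\rho)$. In linear coordinates in which $g(x)$ is Euclidean, all derivatives of $g$ are then bounded on this ball, uniformly in $x$. Interior elliptic estimates therefore give
\[
\sup_{\calE(x,\rho)}|\eta|^2\lesssim\frac1{\vol\calE(x,\rho)}\int_{\calE(x,2\rho)}|\eta|^2.
\]
In the same coordinates, Corollary~\ref{cor:caps}(b) shows that the convex functions $\tau^{-1}u_{\tau K}$ are uniformly bounded on $\calE(x,2\rho)$ after subtraction of affine functions. By the Chern--Levine--Nirenberg inequality, $\int_{\calE(x,\rho)}|\Psi_\tau|\lesssim\vol\calE(x,\rho)$. Together,
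\[
\int_{\calE(x,\rho)}|\Psi_\tau|\,|\eta|\lesssim\int_{\calE(x,2\rho)}(1+|\eta|^2),
\]
uniformly in $x$ and $\tau$. Cover $\RR^N$ by ellipsoids $\calE(x_i,\rho)$ whose doubles have bounded overlap. Since $g$ is complete and $1+|\eta|^2$ is integrable, \eqref{eq:tail} follows by summation.
\end{proof}

\section{Degeneration of the Hodge norm}\label{s:norm}

We keep the setting of \S\ref{s:Hodge} and describe how the Hodge norm behaves along a ray of polarizations.

\begin{theorem}\label{thm:norm}
Let $v$ be polarizing and let $0\le\nabla^2f\le\nabla^2v$. Write $M=L_f$ and $\|\cdot\|_s=\|\cdot\|_{v+sf}$ for $s\ge0$. For every $\alpha\in\calH$ the following holds.
\begin{enuma}
\item $(1+s)^{-N/2}\|\alpha\|_0\le\|\alpha\|_s\le(1+s)^{N/2}\|\alpha\|_0$.
\item $\|\alpha\|_s\le2\|\alpha\|_0+c\,\|M\alpha\|_0$, where $c$ depends only on $s$ and $N$.
\item If $M\alpha=0$, then $\|\alpha\|_s$ is non-increasing in $s$.
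\item If $M^2\alpha=0$, then $\|M\alpha\|_s\to0$ as $s\to\infty$.
\end{enuma}
\end{theorem}

We first compute two derivatives. Let $(\cdot,\cdot)_s$ be the Hodge inner product, and let $\Lambda_s$ and $M^*$ be the adjoints of $L_s=L_{v+sf}$ and $M$ with respect to it. Put $\Theta_s=[M,\Lambda_s]$.

\begin{lemma}\label{lem:variation}
The function $F(s)=\|\alpha\|_s^2$ is smooth, and
\[
F'=-(\Theta_s\alpha,\alpha)_s,\qquad F''=\|\Theta_s\alpha\|_s^2+\|M^*\alpha\|_s^2-\|M\alpha\|_s^2.
\]
Moreover, the operator norm of $\Theta_s$ with respect to $\|\cdot\|_s$ is at most $N/(1+s)$.
\end{lemma}

\begin{proof}
At each point, $\omega_f$ is diagonal in a unitary frame for $\omega_{v+sf}$, with eigenvalues in $[0,1/(1+s)]$. The commutator of $\omega_f\wedge$ with the adjoint of $\omega_{v+sf}\wedge$ is the corresponding linear combination of the counting operators of the $N$ complex coordinates. Since $\omega_{v+sf}\wedge$ and its adjoint commute with the harmonic projection, the pointwise $\mathfrak{sl}_2$-relations pass to $\calH$. They show that $\Theta_s$ is self-adjoint of norm at most $N/(1+s)$, and that
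\[
[\Theta_s,L_s]=2M,\qquad[\Theta_s,\Lambda_s]=-2M^*.
\]
The Lefschetz decomposition expresses $\Lambda_s$ through $L_s$ and the inverses of the maps $L_s^{N-2p}\colon\calH^p\to\calH^{N-p}$. Hence $\Lambda_s$ depends smoothly on $s$. As $M$ and $\Lambda_s$ are symmetric for the pairing $\langle\cdot,\cdot\rangle$, the operator $\Theta_s$ is skew for it.

Let $\gamma_s$ solve $\gamma_s'=\frac12\Theta_s\gamma_s$ with $\gamma_0=\mathrm{id}$. Then $\gamma_s$ preserves the grading and the pairing, and $\gamma_s^{-1}L_s\gamma_s$ has derivative zero. By \eqref{eq:Weil}, we obtain $(\alpha,\beta)_s=(\gamma_s^{-1}\alpha,\gamma_s^{-1}\beta)_0$ and $\Lambda_s=\gamma_s\Lambda_0\gamma_s^{-1}$. It follows that $\frac d{ds}(\alpha,\beta)_s=-(\Theta_s\alpha,\beta)_s$ and $\Lambda_s'=-M^*$. Thus $\Theta_s'=-[M,M^*]$, and both formulas follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
Assume $\alpha\ne0$. By Lemma~\ref{lem:variation}, $|(\log F)'|\le N/(1+s)$, which gives (a). Put $\varrho=\|M\alpha\|_0^2/\|\alpha\|_0^2$. The lemma, the Cauchy--Schwarz inequality, and (a) give
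\[
(\log F)''\ge-\|M\alpha\|_s^2/F\ge-(1+s)^{2N}\varrho.
\]
Hence, on any interval $[0,s']$,
\[
(\log F)'\le\frac N{1+s'}+s'(1+s')^{2N}\varrho.
\]
If $\varrho=0$, letting $s'\to\infty$ proves (c). For (b), take $s'=2Ns$ and integrate over $[0,s]$ to get
\[
\log\frac{F(s)}{F(0)}\le\frac12+2Ns^2(1+2Ns)^{2N}\varrho.
\]
If the last term is at most $\frac12$, then $\|\alpha\|_s\le2\|\alpha\|_0$. Otherwise $\|\alpha\|_0$ is bounded by a multiple of $\|M\alpha\|_0$ depending only on $s$ and $N$, and (a) applies.

For (d), put $\beta=M\alpha$. Applying (b) to the pair $v+sf$, $(1+s)f$ and (c) to $\beta$, we find
\[
\|\alpha\|_{4s+3}\le2\|\alpha\|_s+c(1+s)\|\beta\|_0.
\]
Together with (a) for the same pair, this yields $\|\alpha\|_s=O(1+s)$. The function $G(s)=\|\beta\|_s^2=(\alpha,M^*\beta)_s$ is non-increasing. By Lemma~\ref{lem:variation}, for some $c'>0$,
\[
G''\ge\|M^*\beta\|_s^2\ge c'G^2/(1+s)^2.
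\]
If $G$ had a positive limit, integration would give $-G'\ge c''/(1+s)$ with $c''>0$. This contradicts $G\ge0$.
\end{proof}

\section{The Hodge--Riemann relations}\label{s:HR}

Until the end of \S\ref{ss:proofs} we assume that $\phi\mu_{C_0}\Omega\equiv0$ and that $C_0$ satisfies Theorem~\ref{thm:A}(a). Put $N=n+m=2(r+m)$ and write the points of $\RR^N$ as $(x,t)$ with $x\in\RR^n$. Let $\calF_0$ consist of $B$, of $C_0,\dots,C_m$, and of the bodies occurring in $\phi$. We apply \S\ref{s:Hodge} to $\calF=\calF_0\cup\{H\}$, with $H$ and $Z$ as in \eqref{eq:Cayley}. Put
\[
u=\sum_{K\in\calF_0}u_K.
\]
For $a\ge0$ and $b\ge1$, let $\|\cdot\|_{a,b}$ be the Hodge norm associated with $L_u+aL_{C_0}+bL_H$. It can be computed from the polarizing function $u+au_{C_0}+bu_H$ or, if $a\ge1$, from
\[
v_{a,b}=u+u_{aC_0}+u_{bH}.
\]
We use the first choice when applying Theorem~\ref{thm:norm}. The advantage of the second is that, by Corollary~\ref{cor:caps}(a), $\nu(v_{a,b})$ is bounded independently of $a$ and $b$. Implied constants may now depend on the bodies and on $\phi$, but never on $a$ or $b$.

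For a homogeneous polynomial $\psi$ in bodies $K\subset\RR^n$ with admissible $u_K$, define
\[
[\psi]=(\psi Z)(L)1\in\calH.
\]
The class $\alpha=[\phi]$ lies in the middle degree $\calH^{N/2}$. The main step is to show that it is almost primitive for suitable $a$ and $b$.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is $a\ge1$ with $\limsup_{b\to\infty}\|L_u\alpha\|_{a,b}\le\varepsilon$.
\end{theorem}

The proof is divided into a series of auxiliary statements.

\subsection{Uniform bounds}

\begin{proposition}\label{pro:descent}
\begin{enuma}
\item $L_H[\psi]=0$.
\item $\langle[\psi],[\psi']\rangle=(-1)^mn!\,V(\psi\psi'\Omega)$ if the degrees of $\psi$ and $\psi'$ add up to $2r$. The mixed volume is taken in $\RR^n$.
\item Let $\psi$ involve only bodies from $\calF_0$ and satisfy $\psi\Omega\equiv0$. Let $\beta=[\psi]$ or $\beta=L_f[\psi]$ with $f$ admissible. Then $\lim_{b\to\infty}\|\beta\|_{a,b}=0$ for every $a\geq0$.
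\item If $\beta=\alpha$ or $\beta=L_f\alpha$, then $\limsup_{b\to\infty}\|\beta\|_{a,b}\le2\|\beta\|_{0,1}$ for every $a\geq0$.
\end{enuma}
\end{proposition}

\begin{proof}
Item (a) follows from Lemma~\ref{lem:Cayley} and Theorem~\ref{thm:relations}. Write $Z=\mu_HZ'+(-1)^m\Omega$. By (a) and \eqref{eq:degree}, the left-hand side of (b) is $(-1)^mN!\,V(\psi\psi'\Omega Z)$, computed in $\RR^N$. A mixed volume with more than $n$ arguments in $\RR^n$ vanishes, so we may replace $Z$ by $\mu_H^m$. Since $H$ projects onto the standard simplex in $\RR^m$, (b) follows from \eqref{eq:proj}.

In (c), Lemma~\ref{lem:current} and Theorem~\ref{thm:relations} give $(\psi\Omega)(L)1=0$. Hence $\beta=L_H\beta'$ for some $\beta'$, and $L_H^2\beta'=0$ by (a). Now apply Theorem~\ref{thm:norm}(d).

Finally, Theorem~\ref{thm:norm}(b) gives $\|\beta\|_{a,b}\le2\|\beta\|_{0,b}+c(a)\|L_{C_0}\beta\|_{0,b}$. Here $\|\beta\|_{0,b}\le\|\beta\|_{0,1}$ by (a) and Theorem~\ref{thm:norm}(c). The last term tends to zero by (c) with $\psi=\phi\mu_{C_0}$. This proves (d).
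\end{proof}

\subsection{Concentration of harmonic forms}
For $a,b\ge1$, let $\Psi_{a,b}$ be the $v_{a,b}$-harmonic representative of $L_u\alpha$. Using the $L^2$ norm of the same metric, put
\[
\varkappa(R)=\sup_{a\ge1}\ \limsup_{b\to\infty}\big\|\mathbf 1_{\{|x|\ge R\}}\Psi_{a,b}\big\|.
\]

\begin{proposition}\label{pro:tight}
One has $\varkappa(R)\to0$ as $R\to\infty$.
\end{proposition}

\begin{proof}
For $K\in\calK_+^\infty(\RR^n)$, Corollary~\ref{cor:caps}(b) and (c) give $g_K\le c_Kg_B$, so $u_K$ is admissible. Let $K$ tend to the Minkowski sum of $\calF_0$. By \ref{H4}, \eqref{eq:degree}, and the continuity of mixed volumes, $\|(L_u-L_K)1\|_{0,1}\to0$. Applying the bounded operator $(\phi Z)(L)$, we get $\|(L_u-L_K)\alpha\|_{0,1}\to0$. In view of Proposition~\ref{pro:descent}(d), it suffices to prove the claim with $L_K\alpha$ in place of $L_u\alpha$, for a fixed $K\in\calK_+^\infty(\RR^n)$. Constants may now depend on $K$.

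Fix a smooth $\zeta\colon\RR\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$, and put $h=\zeta(|x|)h_K(x)$. By Corollary~\ref{cor:caps}(e), $|\nabla^2h|\lesssim g_B$. By Lemma~\ref{lem:caps}(b), $d(u_K-h)$ is bounded with respect to $g_B$. Hence $L_K=L_h$. Since $\nabla^2v_{a,b}\ge g_B$, all bounds with respect to $g_B$ carry over to the metrics $v_{a,b}$.

We next express $\nabla^2h$, for large $|x|$, through Hessians of functions that act almost trivially on $\alpha$. The form $\nabla^2h_K$ is homogeneous of degree $-1$ and has $x$ in its kernel. Thus there are finitely many functions $\vartheta_j(x)=\langle y_j,x\rangle/|x|$, $y_j\in\RR^n$, and smooth $0$-homogeneous functions $q_j$ such that
\[
\nabla^2h_K=\sum_jq_j\,|x|\,d\vartheta_j^2.
\]
For $k\ge1$ define the complex-valued functions
\[
f_j(x)=\zeta(|x|/k^2)\,k^{-2}|x|\,e^{\sqrt{-1}k\vartheta_j(x)}.
\]
They are treated by taking real and imaginary parts. By Corollary~\ref{cor:caps}(e), on $\{|x|\ge1\}$ the $g_B$-lengths of $d\log|x|$ and $|x|^{1/2}d\vartheta_j$ are bounded, as are those of $|x|^{1/2}dq_j$. Differentiating, we obtain
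\begin{equation}\label{eq:corrugation}
\big|\nabla^2f_j+e^{\sqrt{-1}k\vartheta_j}|x|\,d\vartheta_j^2\big|\lesssim k^{-1}g_B\qquad\text{for }|x|\ge2k^2.
\end{equation}
On $\{k^2\le|x|\le2k^2\}$, the cut-off factor and the remaining factor of $f_j$ are both bounded with respect to $g_B$, together with their first two derivatives, uniformly in $k$. Hence $|\nabla^2f_j|\lesssim g_B$ everywhere, and $f_j=0$ for $|x|\le k^2$. Since $\alpha$ has a bounded representative and the volume is finite,
\begin{equation}\label{eq:small}
\|L_{f_j}\alpha\|_{0,1}\to0\qquad\text{as }k\to\infty.
\end{equation}

Let $R\ge4k^4$. The function $\sigma=\zeta(2\log|x|/\log R)$ vanishes for $|x|\le R^{1/2}$ and equals $1$ for $|x|\ge R$. Put $\chi_j=-\sigma q_je^{-\sqrt{-1}k\vartheta_j}$. Then $|\chi_j|\lesssim1$ and $|d\sigma|+|d\chi_j|\lesssim k/\log R$, and by \eqref{eq:corrugation}
\[
\Big|\sigma\omega_h-\sum_j\chi_j\omega_{f_j}\Big|\lesssim k^{-1}.
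\]
Let $P$ be the harmonic projection for $v_{a,b}$ and $\Phi$ the harmonic representative of $\alpha$. Commuting $\sigma$ and $\chi_j$ with $P$ by means of Theorem~\ref{thm:gap}(b), we find
\[
\|\sigma P(\omega_h\wedge\Phi)\|\lesssim\sum_j\|P(\omega_{f_j}\wedge\Phi)\|+\Big(\frac1k+\frac k{\log R}\Big)\|\Phi\|.
\]
The forms $P(\omega_h\wedge\Phi)$ and $P(\omega_{f_j}\wedge\Phi)$ are the harmonic representatives of $L_K\alpha$ and $L_{f_j}\alpha$. By Proposition~\ref{pro:descent}(d), the upper limit of the right-hand side as $b\to\infty$ is
\[
\lesssim\sum_j\|L_{f_j}\alpha\|_{0,1}+\frac1k+\frac k{\log R},
\]
uniformly in $a$. Let $R\to\infty$ and then $k\to\infty$, and use \eqref{eq:small}.
\end{proof}

\subsection{The normal cones}
The hypothesis on the normal cones enters only through the next lemma.

\begin{lemma}\label{lem:cones}
There is a constant $\kappa$ with the following properties.
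\begin{enuma}
\item If $a,R\ge1$ and $|x|\le R$, then $\nabla^2u(x)\le\kappa R^2g_{aC_0}(x)$.
\item For every $R'\ge1$ there is $a\ge1$ such that, whenever $1\le|x|\le R'$, the inequality $\nabla^2u(x)\le\kappa\,g_{aC_0}(x)$ holds on a subspace of $\RR^n$ of codimension at most two.
\end{enuma}
\end{lemma}

\begin{proof}
Write $g=g_{aC_0}(x)$. Since $C_0$ has interior points, Corollary~\ref{cor:caps} gives
\begin{equation}\label{eq:basic}
\nabla^2u(x)[\xi]\lesssim|\xi|^2,\qquad\nabla^2u(x)[x]+g[x]\lesssim1,\qquad g[\xi]\gtrsim\frac{|\xi|^2}{(1+|x|)^2}.
\end{equation}
This proves (a).

We claim that if $a$ is large and $1\le|x|\le R'$, then $g[\xi]\ge|\xi|^2$ on a subspace $E\subset x^\perp$ of dimension at least $n-3$. Otherwise there are $a_j\to\infty$, $x_j\to x\ne0$, and three-dimensional subspaces $F_j\subset x_j^\perp$ converging to some $F\subset x^\perp$, such that $g_{a_jC_0}(x_j)[\xi]\le|\xi|^2$ on $F_j$. Choose $y_j\in C_0$ with $\langle x_j,y_j\rangle=h_{C_0}(x_j)$. We may assume $y_j\to y$. By Lemma~\ref{lem:caps}(a) and (c), there is $c>0$ such that
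\[
0\le h_{C_0}(x_j+\xi)-\langle y_j,x_j+\xi\rangle\le1/a_j\qquad\text{for }\xi\in F_j,\ |\xi|\le c.
\]
In the limit, the normal cone of $C_0$ at $y$ contains $x+\xi$ for all $\xi\in F$ with $|\xi|\le c$. Its dimension is thus at least four, a contradiction.

Let $s\in\RR$ and $\xi\in E$. By \eqref{eq:basic}, $s^2\lesssim g[sx+\xi]$. Therefore also $|\xi|^2\le g[\xi]\lesssim g[sx+\xi]+s^2\lesssim g[sx+\xi]$, and so
\[
\nabla^2u(x)[sx+\xi]\lesssim s^2+|\xi|^2\lesssim g[sx+\xi].
\]
The constants do not depend on $R'$. This proves (b) with the subspace $\RR x\oplus E$.
\end{proof}

\subsection{Proofs of the inequality and of the equality cases}\label{ss:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $0<\delta<1$ and $1\le R\le R'$, and choose $a$ as in Lemma~\ref{lem:cones}(b). We compare $v=v_{a,b}$ with the polarizing function $v^\delta=\delta u+u_{aC_0}+u_{bH}$. The class $L_u\alpha$ lies in $\calH^{N/2+1}$, so by \ref{H1}
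\[
\|L_u\alpha\|^2_{a/\delta,b/\delta}=\delta^2\|L_u\alpha\|^2_{v^\delta}.
\]
Let $\lambda_1,\dots,\lambda_N\in[\delta,1]$ be the eigenvalues of $\nabla^2v^\delta$ relative to $\nabla^2v$, and put $J=\prod\lambda_i^{-1}$. When we pass from $v$ to $v^\delta$, the pointwise squared norm of a form is multiplied by at most $J^2$, and the volume form is multiplied by $J^{-1}$. Since $\Psi_{a,b}$ represents $L_u\alpha$,
\[
\|L_u\alpha\|^2_{a/\delta,b/\delta}\le\delta^2\int_XJ\,|\Psi_{a,b}|^2,
\]
where the integral refers to the metric $v$.

The function $u$ does not depend on $t$, and $\nabla^2u_{bH}\ge0$. By Lemma~\ref{lem:cones} and the min-max principle, all $\lambda_i$ are at least $(1+\kappa R^2)^{-1}$ where $|x|\le R$, and all but two of them are at least $(1+\kappa)^{-1}$ where $R\le|x|\le R'$. Thus
\[
J\le\begin{cases}(1+\kappa R^2)^N&\text{if }|x|\le R,\\(1+\kappa)^N\delta^{-2}&\text{if }R\le|x|\le R',\\\delta^{-N}&\text{everywhere.}\end{cases}
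\]
Using Proposition~\ref{pro:descent}(d) on the first region, we conclude that
\[
\limsup_{b\to\infty}\|L_u\alpha\|^2_{a/\delta,b}\le4\delta^2(1+\kappa R^2)^N\|L_u\alpha\|_{0,1}^2+(1+\kappa)^N\varkappa(R)^2+\delta^{2-N}\varkappa(R')^2.
\]
By Proposition~\ref{pro:tight}, the right-hand side is at most $\varepsilon^2$ if we choose first $R$, then $\delta$, and then $R'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}, \textnormal{(a)}$\Rightarrow$\textnormal{(b)}]
By Proposition~\ref{pro:descent}(b), $(-1)^{N/2}\langle\alpha,\alpha\rangle=n!\,Q(\phi)$. By items (a) and (c) of the same proposition, $L_H\alpha=0$ and $\|L_{C_0}\alpha\|_{a,b}\to0$ as $b\to\infty$. Let $a$ be given by Theorem~\ref{thm:main}. Then \ref{H3}, applied to $L_u+aL_{C_0}+bL_H$, yields
\begin{equation}\label{eq:final}
n!\,Q(\phi)\ge\limsup_{b\to\infty}\|\alpha\|_{a,b}^2-c\,\varepsilon^2,
\end{equation}
with $c$ depending only on $N$. Since $\varepsilon$ is arbitrary, $Q(\phi)\ge0$.
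\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(a) The normal cones of $C_0$ have dimension at most one, so the above applies. Clearly $\phi\Omega\equiv0$ implies $Q(\phi)=0$. Conversely, let $Q(\phi)=0$ and $K\in\calK^\infty_+(\RR^n)$. Then $K$ is a summand of a multiple of $C_0$. By Corollary~\ref{cor:caps} and \ref{H2}, the operator norm of $L_K$ with respect to $\|\cdot\|_{a,b}$ is $\lesssim1/a$ for $a\ge1$.

Put $W=\sum_{K'\in\calF_0}\mu_{K'}+a\mu_{C_0}$. Applying \ref{H3} to $[1]\in\calH^m$, and using $N-2m=2r$ and Proposition~\ref{pro:descent}(a) and (b), we get
\[
\|[1]\|_{a,b}^2\le n!\,V(W^{2r}\Omega)+c\,\|[W^{2r+1}]\|_{a,b}^2.
\]
The first term is $\lesssim a^{2r}$. The second tends to zero as $b\to\infty$ by Proposition~\ref{pro:descent}(c), because $W^{2r+1}\Omega$ has degree $n+1$. Hence $\limsup_{b\to\infty}\|[\mu_K^r]\|_{a,b}\lesssim1$, uniformly in $a\ge1$. With $a$ as in \eqref{eq:final}, we obtain
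\[
n!\,|V(\phi\mu_K^r\Omega)|=|\langle\alpha,[\mu_K^r]\rangle|\lesssim\limsup_{b\to\infty}\|\alpha\|_{a,b}\lesssim\varepsilon.
\]
Thus $V(\phi\mu_K^r\Omega)=0$. By continuity this holds for all convex bodies $K$.

(b) We may assume $m\ge1$. Suppose that $\phi\mu_{C_1}\Omega'\equiv0$, where a ball rolls freely in $C_1$ and $\Omega'$ is any monomial of degree $m-1$. Given $K\in\calK_+^\infty(\RR^n)$, write $sC_1=K+K'$ with $s>0$ and a convex body $K'$. Then $\phi$ is primitive when $C_1$ plays the role of $C_0$ and either $\mu_K\Omega'$ or $\mu_{K'}\Omega'$ plays the role of $\Omega$. By Theorem~\ref{thm:A}, the numbers $(-1)^rV(\phi^2\mu_K\Omega')$ and $(-1)^rV(\phi^2\mu_{K'}\Omega')$ are non-negative. Their sum is zero, so (a) gives $\phi\mu_K\Omega'\equiv0$. By continuity this holds for every convex body $K$. In this way we can replace $C_1,\dots,C_m$ one after another by arbitrary bodies, and therefore $\phi\equiv0$. The converse is trivial.
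\end{proof}

\subsection{Necessity of the condition}
The implication (b)$\Rightarrow$(c) of Theorem~\ref{thm:A} is trivial. The remaining implication rests on the convex-geometric version of blowing up a point; compare \cite[\S6]{vanHandel}. As usual, mixed volumes are extended to differences of support functions.

\begin{proof}[Proof of Theorem \ref{thm:A}, \textnormal{(c)}$\Rightarrow$\textnormal{(a)}]
Suppose that a normal cone of $C_0$ contains four linearly independent vectors, and let $E$ be their span. Then $h_{C_0}$ is linear on a non-empty open cone $U\subset E$. Let $C_1,\dots,C_{n-4}$ be segments spanning $E^\perp$. By \eqref{eq:proj}, all relevant mixed volumes are, up to a common positive factor, the mixed volumes $V_E$ of the projections to $E$.

Choose a simplex $S\subset E$ with a vertex whose normal cone lies in $U\cup\{0\}$, and let $S'$ arise from $S$ by cutting off a small simplex at this vertex. On the unit sphere of $E$, the function $f=h_{S'}-h_S$ is supported in $U$. Since
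\[
\vol\big((1-s)S+sS'\big)=\vol(S)-s^4\vol(S\setminus S'),\qquad0\le s\le1,
\]
we have $V_E(f,f,f,f)<0$. Averaging over rotations of $E$ close to the identity makes $f$ smooth and preserves both properties. Extend $f$ smoothly to $S^{n-1}$ and write $f=h_A-h_{A'}$ with $A,A'\in\calK_+^\infty(\RR^n)$. Put $\phi=(\mu_A-\mu_{A'})^2$.

Mixed area measures in $E$ having $C_0|E$ as an argument vanish on $U$. Hence $V_E(f,f,C_0|E,K|E)=0$ for all $K$, and $\phi$ is primitive. However, $Q(\phi)$ is a positive multiple of $V_E(f,f,f,f)<0$.
\end{proof}

\begin{remark}\label{rem:equality}
The body $C_0=B^2\times[0,1]^2\subset\RR^4$, where $B^2$ is the unit disc, has normal cones of dimension at most three. On the open cone $U=\{(x_1,x_2)\ne0,\ x_3>0,\ x_4>0\}$, the Hessian of $h_{C_0}$ has rank one. Let $f=h_A-h_{A'}\ge0$ be non-zero, smooth, and supported in $U\cap S^3$, and put $\phi=(\mu_A-\mu_{A'})\mu_{C_0}$. Then $V(f,C_0,C_0,K)=0$ for all $K$, so $\phi$ is primitive and $Q(\phi)=0$. But $\phi\not\equiv0$, since $V(f,C_0,B,B)>0$. Thus Theorem~\ref{thm:B}(a) does not extend to all bodies covered by Theorem~\ref{thm:A}.
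\end{remark}

\end{document}
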